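\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\BB{\mathcal{B}}
\def\MM{\mathcal{M}}
\def\NN{\mathcal{N}}
\def\e{\mathbf{e}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Weak mixing for billiard maps in rational polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the eigenvalues of the billiard map of a non-integrable rational
polygon in almost every direction. Unless the table is a rectangle or one of
three triangles, they are $1$ and $-1$, so that the second iterate of the map
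is weakly mixing on each of its two ergodic components. More generally, for
every translation surface and every polygonal section, we decide whether the
return map is weakly mixing in almost every direction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Eigenvalues of the billiard map}
Let $P$ be a polygon, that is, a compact connected region of the plane bounded
by finitely many disjoint simple closed polygonal curves. Assume that $P$ is
\emph{rational}: the linear parts of the reflections in its sides generate a
finite group $G$. A billiard trajectory launched in the direction $\theta$ then
travels only in the directions of $G\theta$. Passing from each collision to the
next defines the \emph{billiard map} $\BB_\theta$, an interval exchange
transformation on the set of collisions with outgoing direction in $G\theta$.

The map $\BB_\theta$ is ergodic for almost every $\theta$ \cite{KMS} and is
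never mixing \cite{Ka}. It also has an evident eigenvalue. When $G$ acts freely
on $G\theta$, the function equal to $\det g$ on the collisions with outgoing
direction $g\theta$ changes sign at each step. The question is whether there
are eigenvalues other than $\pm1$.

For the billiard \emph{flow}, weak mixing is now understood. After early
examples of E.~Gutkin and A.~Katok \cite{GK}, the regular polygons were treated
by A.~Avila and V.~Delecroix \cite{AD}, and all rational polygons by
F.~Arana-Herrera, J.~Chaika and G.~Forni \cite{ACF}. These theorems do not
decide the question for the map, because the eigenvalues of a flow do not
determine those of its sections. As far as we know, it was open even for the
regular pentagon.

Call $P$ \emph{integrable} if it is a rectangle or a triangle with angles
$(\frac\pi3,\frac\pi3,\frac\pi3)$, $(\frac\pi2,\frac\pi4,\frac\pi4)$ or
$(\frac\pi2,\frac\pi3,\frac\pi6)$.

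\begin{theorem}\label{thm:billiard}
Let $P$ be a rational polygon. If $P$ is not integrable then, for almost every
$\theta$, the only eigenvalues of $\BB_\theta$ are $1$ and $-1$. If $P$ is
integrable then, for almost every $\theta$, the map $\BB_\theta$ has an
eigenvalue which is not a root of unity.
\end{theorem}

In the first case $\BB_\theta^2$ has two ergodic components and is weakly
mixing on both. The list of exceptions is much shorter than for the flow. For
instance, in the L-shaped table made of three squares the flow is weakly mixing
in no direction, whereas the map typically has no eigenvalue besides $\pm1$.

\subsection{Sections of translation flows}
Let $(S,\Sigma,\omega)$ be a translation surface of area one. Here $S$ is
closed and connected, and $\Sigma$ is a finite non-empty set containing the
zeros of the Abelian differential $\omega$. We view $H^1(S;\R)$ as the subspace
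of $H^1(S\setminus\Sigma;\R)$ on which all \emph{residues}, the periods along
small loops around the points of $\Sigma$, vanish. Let $V$ be the
\emph{tautological plane}, spanned by $[\Re\omega]$ and $[\Im\omega]$, and let
$V^\perp$ be its symplectic orthogonal in $H^1(S;\R)$.

A \emph{section} is a non-empty finite union $\Lambda$ of saddle connections
which meet only in $\Sigma$. Any finite union of straight segments becomes a
section once $\Sigma$ is enlarged. If $\theta$ is transverse to $\Lambda$, let
$R_\theta$ be the first return map to $\Lambda$ of the flow in the direction
$\theta$. Counting crossings with $\Lambda$, positively in the sense of the
flow, defines a non-zero class $h_\theta\in H^1(S\setminus\Sigma;\Z)$.

\begin{theorem}\label{thm:section}
For every translation surface and every section, the following holds for almost
every $\theta$.
\begin{enumerate}
\item If $V$ is defined over $\Q$ and contains $h_\theta$, then $R_\theta$ has
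an eigenvalue which is not a root of unity.
\item Otherwise the eigenvalues of $R_\theta$ are exactly the $m$-th roots of
unity, where $m$ is the largest integer dividing $h_\theta$ in
$H^1(S\setminus\Sigma;\Z)$.
\end{enumerate}
\end{theorem}

If $\Lambda$ is a single saddle connection then $m=1$, since a first return
orbit closes up into a loop with one crossing. So $R_\theta$ is weakly mixing
in case (2). As $\theta$ varies, the length vector of $R_\theta$ runs along
straight segments in the space of interval exchanges, of the kind on which
Y.~Minsky and B.~Weiss studied unique ergodicity \cite{MW}. Thus the typical
weak mixing proved by Avila and Forni \cite{AF} for Lebesgue measure persists on
each such segment, with one explicit kind of exception.

Both theorems come from a statement about a cohomological equation. Write
$\e(x)=\exp(2\pi ix)$, and let $\phi_v$ be the flow in the direction $\theta$.

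\begin{definition}
Let $c\in H^1(S\setminus\Sigma;\R)$ be represented by a smooth closed form
$\alpha$. We say that $c$ is \emph{resonant} in the direction $\theta$ if there
is a measurable function $f$ of modulus one on $S$, called a \emph{transfer
function}, such that for every $v$ and almost every $x$
\[
f(\phi_vx)=\e\Big(\int_x^{\phi_vx}\alpha\Big)f(x),
\]
the integral being taken along the orbit.
\end{definition}

This does not depend on the choice of $\alpha$. The resonant classes form a
group. It contains the integer classes, and also the line $V_\theta\subset V$
of constant forms vanishing on the direction $\theta$.

\begin{theorem}\label{thm:line}
Let $a,b\in H^1(S\setminus\Sigma;\R)$ with $b\notin V^\perp$. For almost every
$\theta$, every class in $a+\R b$ which is resonant in the direction $\theta$
belongs to $H^1(S\setminus\Sigma;\Z)+V_\theta$.
\end{theorem}

The case $a=0$, $b=[\Im\omega]$ is the one that governs the flow, and gives back
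the characterization of typical weak mixing in \cite{ACF}.

\subsection{Further comments}
By a criterion of W.~Veech \cite{Ve}, renormalization brings a resonant class
closer and closer to the integer lattice, at the times when the renormalized
surface lies in a compact set. If $h_\theta$ has a non-zero residue, this is
already enough to exclude irrational eigenvalues. That is the mechanism behind
the results on permutations of type W in \cite{Ve,BN}. The difficult case is
the one without residues, which includes the pentagon and the L-shaped tables.

Our starting point is the main idea of \cite{AD}. One first proves that the
nearest integer class eventually stops \emph{jumping} during the excursions to
the cusps. Only countably many cases then remain, and they are excluded by the
expansion of the Kontsevich--Zorich cocycle. On a Veech surface all late jumps
are ruled out in \cite{AD} by means of tunneling curves which wind around large
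cylinders. A general surface need not have such cylinders. We prove instead
that a jump forces the non-tautological part of the error to be large compared
with the inverse of the distortion along the excursion. We then show that this
almost surely happens only finitely often.

The proof also owes much to \cite{ACF}. There, partial rigidity at every scale
prevents an interval of candidate eigenvalues from splitting, and the expansion
comes from \cite{EMM,Fi,CE,CF}. Lemmas~\ref{lem:jump}(2) and~\ref{lem:near}
below are variants of the first of these ideas. Both \cite{AD} and \cite{ACF}
deal with a line contained in $V$, so that the non-tautological part of the
error does not depend on the unknown eigenvalue. For a section it does. It may
also have components outside the Galois conjugates of $V$, including components
which the cocycle does not expand at all. These are the new difficulties dealt
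with in Section~\ref{sec:generic}. Unlike \cite{AD}, we obtain no bound on the
Hausdorff dimension of the exceptional directions.

\section{Preliminaries}

\subsection{The Teichm\"uller disc}
The group $\SL(2,\R)$ acts on translation surfaces through their charts. Let
$r_\theta$ be the rotation of angle $\theta$ and put
\[
g_T=\begin{pmatrix}e^T&0\\0&e^{-T}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]
Since $\omega$ may be rotated, it suffices to study the directions $(-s,1)$
with $s\in[0,1)$. From now on $\phi_v$ is the flow of this constant vector
field, that is, the vertical flow of $u_s\omega$. The line $V_\theta$ is spanned
by $\nu_s=[\Re\omega+s\Im\omega]$. Probabilities and expectations refer to
Lebesgue measure in $s$.

All the forms $g\omega$ live on the same surface $S$, so the
Kontsevich--Zorich cocycle is described by a family of norms on the fixed space
$H^1(S;\R)$. We write $\|\cdot\|_z$ for the Hodge norm of $g_Tu_s\omega$, where
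$z=s+ie^{-2T}$. At this point $\nu_s$ and $[\Im\omega]$ are orthogonal, with
norms $e^{-T}$ and $e^T$. The upper half-plane carries the metric
$|dz|/(2\Im z)$, whose Laplacian is
\begin{equation}\label{eq:laplace}
\Delta=\partial_T^2+2\partial_T+4e^{-4T}\partial_s^2 .
\end{equation}

For a dyadic interval $I\subset[0,1)$ with left endpoint $s_I$ we set
\[
T_I=-\tfrac12\log|I|,\qquad \omega_I=g_{T_I}u_{s_I}\omega,\qquad
\|\cdot\|_I=\|\cdot\|_{s_I+i|I|}.
\]
If $s\in I$ then $g_{T_I}u_s\omega=u_{s'}\omega_I$ for some $s'\in[0,1)$. The
flat metrics of these two surfaces, and their Hodge norms, agree up to a
factor~$2$.

\subsection{Variation of the Hodge norm}
For $w\in H^1(S;\R)$, let $\hat w$ be the holomorphic form whose real part
represents $w$. It depends on the point of the disc.

\begin{theorem}[Forni \cite{Fo}, see also \cite{FMZ}]\label{thm:forni}
Each translation surface carries a symmetric bilinear form $B$ on its
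holomorphic forms, depending continuously on the surface. Its norm is at most
one, and is less than one on the orthogonal complement of $\omega$. Along a
unit tangent vector to the disc, the derivative of the Hodge product of $w$ and
$w'$ is $2\Re(\zeta B(\hat w,\hat w'))$, where $|\zeta|=1$ and $\zeta$ depends
only on the vector. Moreover
\[
\Delta\log\|w\|=4\frac{\|B(\hat w,\cdot)\|^2}{\|w\|^2}
-2\frac{|B(\hat w,\hat w)|^2}{\|w\|^4}.
\]
\end{theorem}

Hence the real analytic function $\ell(z)=\log\|w\|_z$ satisfies
\begin{equation}\label{eq:forni}
|\nabla\ell|\le1,\qquad
\Delta\ell\ge2\|B(\hat w,\cdot)\|^2/\|w\|^2\ge2|\nabla\ell|^2 .
\end{equation}

Let $F=F(\omega)$ be the set of classes whose norm is constant on the disc. By
\eqref{eq:forni}, these are the classes with $B(\hat w,\cdot)=0$ at every point,
so $F$ is a subspace. The Hodge product of $w\in F$ with any class is constant.
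Thus the Hodge star of $w$ is a constant class, which lies in $F$ again. Also
$F\subset V^\perp$, since every element of $V$ has arbitrarily small norm
somewhere on the disc. With $E=(V\oplus F)^\perp$ we obtain a splitting
\[
H^1(S;\R)=V\oplus F\oplus E
\]
which is orthogonal for all the Hodge norms $\|\cdot\|_z$. Let $p_F$ and $p_E$
be the corresponding projections.

\subsection{Orbit closures and Galois conjugates}\label{sec:closure}
In the next two theorems the genus is at least two and only the zeros are
marked.

\begin{theorem}[Eskin--Mirzakhani--Mohammadi {\cite[\S2]{EMM}}]\label{thm:emm}
In a stratum of area one surfaces, every $\SL(2,\R)$-orbit closure is an affine
invariant submanifold, and is the support of an ergodic invariant probability
measure. Every closed invariant set is a finite union of affine invariant
submanifolds.

If $\NN$ is such a submanifold, or is empty, there is a rotation invariant
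function $\psi_\NN\ge1$ on the stratum, finite exactly outside $\NN$, with the
following properties. Its sublevel sets are relatively compact in the
complement of $\NN$. The ratio $\psi_\NN(gx)/\psi_\NN(x)$ is bounded, uniformly
in $x$, for $g$ in a compact set. Finally, there is $C_0$ such that for every
$\epsilon>0$, all sufficiently large $T$ and all $x$,
\[
\frac1{2\pi}\int_0^{2\pi}\psi_\NN(g_Tr_\theta x)\,d\theta
\le\epsilon\,\psi_\NN(x)+C_0 .
\]
\end{theorem}

\begin{theorem}[Wright \cite{Wr}, Avila--Eskin--M\"oller \cite{AEM}, Filip
\cite{Fi}]\label{thm:galois}
Let $\MM$ be an affine invariant submanifold. Project its tangent bundle to
absolute cohomology, and let $W$ be the sum of the Galois conjugates of the
image. Then $W$ is a flat symplectic subbundle which is defined over $\Q$ and
contains the tautological plane. It has no zero Lyapunov exponent for the affine
measure of $\MM$.
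\end{theorem}

Let $\MM$ be the orbit closure of $\omega$. The family $x\mapsto F(x)$ is
invariant and has closed graph. So $\dim F$ is upper semicontinuous, and its
minimum on $\MM$ is attained at $\omega$. Let $\NN\subset\MM$ consist of the
points where the dimension is larger, together with the self-crossings of
$\MM$. This is a closed invariant set which does not contain $\omega$. Over
$\MM\setminus\NN$ the bundles $F$, $E$ and $W$ are continuous.

At almost every $x\in\MM$, the fiber of $W$ is spanned by classes whose norm
tends to zero in forward or in backward time. These classes are symplectically
orthogonal to $F(x)$. By continuity, $F\subset W^\perp\subset V^\perp$ at
$\omega$. Therefore the projection $\Pi$ onto $W^\perp$ along $W$, which is
defined over $\Q$, satisfies
\begin{equation}\label{eq:Pi}
p_F\Pi=p_F,\qquad \Pi=p_F+p_E\Pi .
\end{equation}
In genus one we have $F=E=0$, and we put $\Pi=0$.

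\subsection{Thick intervals}
The next proposition collects what we need about renormalization. It is proved
in Section~\ref{sec:markov}.

\begin{proposition}\label{prop:markov}
There are constants $C>0$ and $\rho,\gamma\in(0,1)$, and a family of dyadic
intervals, called \emph{thick}, with the following properties. For almost every
$s$, the thick intervals containing $s$ form an infinite sequence
$[0,1)=J_0\supset J_1\supset\cdots$. Writing $T_i=T_{J_i}$, we have:
\begin{enumerate}
\item if $J$ is thick, every saddle connection of $(S,\Sigma,\omega_J)$ has
length at least $1/C$, and $\Pi$ has norm at most $C$ for $\|\cdot\|_J$;
\item $T_{i+1}-T_i\ge1$ and $\EE(e^{\rho(T_{i+1}-T_i)}\mid J_i)\le2$;
\item $\EE(\log\|w\|_{J_{i+1}}-\log\|w\|_{J_i}\mid J_i)\ge2$ for every non-zero
$w\in E$;
\item for almost every $s$ and all large $i$, we have $T_{i+1}-T_i\le\gamma T_i$
and
\[
e^{-(1-2\gamma)T_i}\|w\|_{J_0}\le\|w\|_J\le e^{(1-2\gamma)T_i}\|w\|_{J_0}
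\qquad(w\in V^\perp,\ J\in\{J_i,J_{i+1}\}).
\]
\end{enumerate}
\end{proposition}

Call $s$ \emph{typical} if its sequence $(J_i)$ is infinite, satisfies (4) for
large $i$, and the flow in the direction $(-s,1)$ is ergodic. Almost every $s$
is typical, by the proposition and \cite{KMS}.

\section{Transfer functions}\label{sec:transfer}

In this section $C$ denotes constants which depend only on the surface and on
the family of thick intervals.

\subsection{Tunneling curves and the Veech criterion}
Fix a typical $s$ and a resonant class $c$, with a form $\alpha$ and a transfer
function $f$. Let $x\mapsto x+r$ denote the horizontal flow of $\omega$, and put
\[
\epsilon(T)=\sup_{|r|\le e^{-T}}\int_S
\Big|f(x+r)-\e\Big(\int_x^{x+r}\alpha\Big)f(x)\Big|\,dx .
\]
The horizontal flow acts continuously on $L^1(S)$, and $\int_x^{x+r}\alpha$
tends to zero with $r$ for almost every $x$. Hence $\epsilon(T)\to0$ as
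$T\to\infty$.

A \emph{patch} of a translation surface is a Euclidean disc of radius
$r\le1/10$ such that the concentric disc of radius $10r$ is embedded in
$S\setminus\Sigma$.

\begin{lemma}\label{lem:patch}
Let $I\ni s$ be dyadic, let $D$ be a patch of $\omega_I$, and let $A$ be a
primitive of $\alpha$ on $D$. There is a constant $\zeta$ of modulus one with
\[
\int_D|f\,\e(-A)-\zeta|\le2\epsilon(T_I).
\]
\end{lemma}

\begin{proof}
In the surface $g_{T_I}u_s\omega$, the set $D$ lies in an embedded square
$[0,l]^2\subset S\setminus\Sigma$ with horizontal and vertical sides, where
$l=4r<1$. Extend $A$ to this square. The function $f\e(-A)$ is invariant under
vertical translations there, so it equals almost everywhere a function $\Phi$
of the first coordinate. Horizontal displacements within the square have length
at most $e^{-T_I}$ for $\omega$. Integrating the definition of $\epsilon$ over
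these displacements gives
\[
l\int_0^l\!\!\int_0^l|\Phi(x)-\Phi(x')|\,dx\,dx'\le2l\,\epsilon(T_I).
\]
Take $\zeta=\Phi(x')$ for a suitable $x'$.
\end{proof}

The surfaces $(S,\Sigma,\omega_J)$ with $J$ thick stay in a compact part of
moduli space. This gives a radius $r_0>0$ and the following uniform bounds.
\begin{itemize}
\item[(a)] Non-zero integer classes have norm at least $1/C$.
\item[(b)] Every $w\in H^1(S;\R)$ is represented by a closed form which is
constant on each triangle of a triangulation and has flat norm at most
$C\|w\|_J$.
\item[(c)] There is a basis $(\gamma_j)$ of $H_1(S;\Z)$ with
$\|w\|_J\le C\max_j|w(\gamma_j)|$. Each $\gamma_j$, and the class of a small
loop around each point of $\Sigma$, is represented by a \emph{tunneling curve}:
a closed polygonal curve with at most $C$ sides, of length at most $r_0$, whose
vertices are centers of patches of radius $r_0$.
\end{itemize}
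Indeed, such bounds hold near any given surface, and $r_0$ can be decreased by
subdividing the curves. Chains of patches play here the role of the cycles of
rectangles of \cite{AD}, and the next lemma is a version of the dual Veech
criterion proved there.

\begin{lemma}\label{lem:veech}
The residues of $c$ are integers. If $c\in H^1(S;\R)$, there are classes
$n_i\in H^1(S;\Z)$ with $\|c-n_i\|_{J_i}\le C\epsilon(T_i)$.
\end{lemma}

\begin{proof}
Continue a primitive of $\alpha$ along the patches of a tunneling curve $\Gamma$
of $\omega_{J_i}$. Consecutive patches overlap in a set of area at least
$r_0^2$, so their constants in Lemma~\ref{lem:patch} differ by at most
$C\epsilon(T_i)$. After a full turn the primitive has increased by $c(\Gamma)$.
Thus $\dist(c(\Gamma),\Z)\le C\epsilon(T_i)$. For the first assertion, take
loops around the points of $\Sigma$ and let $i\to\infty$. For the second, round
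each $c(\gamma_j)$ to the nearest integer.
\end{proof}

By (a), the class $n_i$ is uniquely determined for large $i$. We say that $c$
\emph{jumps} at $i$ if $n_{i+1}\ne n_i$.

\subsection{Jumps during an excursion}

\begin{lemma}\label{lem:jump}
There is $\delta_1>0$ such that, for every typical $s$, every resonant
$c\in H^1(S;\R)$ and all large $i$:
\begin{enumerate}
\item if $\Pi n_{i+1}\ne\Pi n_i$, then
$e^{T_{i+1}-T_i}\|p_E\Pi(c-n_i)\|_{J_i}\ge\delta_1$;
\item if $n_{i+1}\ne n_i$ and $p_F(c-n_i)=0$, then
$e^{T_{i+1}-T_i}\|p_E(c-n_i)\|_{J_i}\ge\delta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:forni}, we have
$\|\cdot\|_{J_{i+1}}\le2e^{T_{i+1}-T_i}\|\cdot\|_{J_i}$.

(1) A fixed multiple of $\Pi$ is integral. So by (a), the norm of
$\Pi(n_{i+1}-n_i)$ at $J_{i+1}$ is at least $1/C$. By \eqref{eq:Pi},
\[
\Pi(n_{i+1}-n_i)=p_E\Pi(c-n_i)+p_F(c-n_i)-\Pi(c-n_{i+1}).
\]
The norm of the third term at $J_{i+1}$ tends to zero. So does that of the
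second, because it has the same norm at $J_{i+1}$ as at $J_i$. The first term
therefore has norm at least $1/(2C)$ at $J_{i+1}$, and (1) follows.

(2) Let $\delta>0$ be a small constant. Take $i$ so large that $\epsilon(T_i)$,
$\|c-n_i\|_{J_i}$ and $\|c-n_{i+1}\|_{J_{i+1}}$ are at most $\delta$. Write
\[
c-n_i=w+\lambda\nu_s+\xi[\Im\omega],\qquad w\in E,
\]
and suppose that $e^{T_{i+1}-T_i}\|w\|_{J_i}\le\delta$. We must show that
$n_{i+1}=n_i$. The first two terms have norm at most $C\delta$ at $J_{i+1}$, so
the point is to estimate $\xi$.

Represent $w$ as in (b), and the two other terms by constant forms. The sum
$\beta$ of these forms has flat norm at most $C\delta$ on $\omega_{J_i}$. The
form $\alpha-\beta$ has integer periods, so
$\tilde f=f\,\e(-\int(\alpha-\beta))$ is a well defined function on
$S\setminus\Sigma$. It satisfies
\begin{equation}\label{eq:tilde}
\tilde f(\phi_vx)=\e\Big(\int_x^{\phi_vx}\beta\Big)\tilde f(x),\qquad
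\Big|\int_x^{\phi_vx}\beta-\xi v\Big|\le C\|w\|_{J_i}e^{-T_i}v
\end{equation}
for $v>0$. Fix a patch $D$ of $\omega_{J_i}$ of radius $r_0$. By
Lemma~\ref{lem:patch}, there is a constant $\zeta$ with
$\int_D|\tilde f-\zeta|\le C\delta$.

Let $k=\lceil2/(\pi r_0^2)\rceil$ and $0<v\le e^{T_{i+1}}$. The areas of the
sets $\phi_{-jv}D$, $0\le j\le k$, add up to at least $2$. Hence
$D\cap\phi_{-jv}D$ has area at least $k^{-2}$ for some $1\le j\le k$. On a
subset of positive area of this intersection we have
$|\tilde f\circ\phi_{jv}-\tilde f|\le C\delta$. By \eqref{eq:tilde},
\[
\dist(\xi jv,\Z)\le C\delta .
\]
If $\xi\ne0$, apply this with $v=\min(e^{T_{i+1}},1/(2k|\xi|))$. Then
$|\xi|jv\le1/2$, so $|\xi|v\le C\delta$. If $\delta$ is small this is less than
$1/(2k)$, which forces $v=e^{T_{i+1}}$. In all cases
$|\xi|e^{T_{i+1}}\le C\delta$.

It follows that $\|n_{i+1}-n_i\|_{J_{i+1}}\le C\delta$. For small $\delta$, (a)
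gives $n_{i+1}=n_i$.
\end{proof}

\subsection{Nearby directions}
A resonant class may depend on all the digits of $s$. In order to use
conditional expectations, we need its integer approximation at time $T_i$ to
depend only on $J_i$.

Fix $a,b\in H^1(S;\R)$ with $b\notin V^\perp$, and let
$\mu(s)=\int_S\nu_s\wedge b$. This is a non-zero affine function of $s$. We
remove its zero, if there is one, from the set of typical parameters.

\begin{lemma}\label{lem:near}
Let $Z$ be any set of typical parameters. Suppose given, for each $s\in Z$, a
number $t(s)$ such that $a+t(s)b$ is resonant for $s$, and let $n_i(s)$ be the
integer approximations of this class. Then $Z$ is a countable union of sets
$Z'$, each equipped with a function $i_0:Z'\to\mathbb N$, such that
\[
n_i(s)=n_i(s')\quad\text{and}\quad|t(s)-t(s')|\le e^{-T_i}
\]
whenever $s,s'\in Z'$, $J_i(s)=J_i(s')$ and $i\ge\max(i_0(s),i_0(s'))$.
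\end{lemma}

\begin{proof}
Represent $a$ and $b$ by smooth closed forms $\alpha_a$ and $\alpha_b$ which
vanish near $\Sigma$. Choose a transfer function $f_s$ for
$\alpha_a+t(s)\alpha_b$, and let $\epsilon_s$ be the associated function
$\epsilon$. Put $\Theta_v(x)=\int_x^{\phi_vx}\alpha_b$. By the ergodic theorem,
$\Theta_v/v\to\mu(s)$ in $L^1(S)$. So for each $s$ there is an integer $k$ with
$|\mu(s)|\ge1/k$ such that, for every $v\ge k$,
\begin{equation}\label{eq:mean}
\tfrac12|\mu(s)|v\le|\Theta_v|\le\tfrac32|\mu(s)|v
\end{equation}
outside a set of area $\pi r_0^2/8$.

Split $Z$ according to $k$, and let $\delta>0$ be small in terms of $k$ and $b$.
Since $L^1(S)$ is separable, we can split further into countably many sets $Z'$
on which
\[
\|f_s-f_{s'}\|_{L^1}\le\delta,\qquad
|t(s)-t(s')|\max_{[0,1]}|\mu|\le1/(4k).
\]
Choose $i_0(s)$ so that $\epsilon_s(T_i)\le\delta$ and $r_0e^{T_i}/4\ge k$ for
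$i\ge i_0(s)$.

Now take $s,s',i$ as in the statement and put $d=t(s)-t(s')$. Let $D$ be a patch
of $\omega_{J_i}$ of radius $r_0$, and $A_b$ a primitive of $\alpha_b$ on $D$.
Lemma~\ref{lem:patch}, applied to both $s$ and $s'$, gives a constant $\zeta$
with $\int_D|\e(dA_b)-\zeta|\le5\delta$. Let $D'$ be the concentric disc of
radius $r_0/2$. Up to time $r_0e^{T_i}/4$, the flow with parameter $s$ keeps
$D'$ inside $D$. Hence
\[
\int_{D'}|\e(d\Theta_v)-1|\le10\delta\qquad(0\le v\le r_0e^{T_i}/4).
\]
If $d\ne0$, take $v=\min(r_0e^{T_i}/4,\,1/(4|d\mu(s)|))$, which is at least $k$.
Some point of $D'$ satisfies both \eqref{eq:mean} and
$\dist(d\Theta_v,\Z)\le C\delta$. At this point $|d\Theta_v|\le3/8$, so
$|d\mu(s)|v\le C\delta<1/4$. This forces $v=r_0e^{T_i}/4$. In all cases
$|d|\le Ck\delta e^{-T_i}$, and therefore
\[
\|n_i(s)-n_i(s')\|_{J_i}\le C\delta+|d|\,\|b\|_{J_i}
\le C\delta\,(1+k\|b\|_{J_0}).
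\]
Both conclusions follow if $\delta$ was chosen small enough.
\end{proof}

\section{Eigenvalues in almost every direction}\label{sec:generic}

In this section we use two estimates on the cocycle,
Propositions~\ref{prop:overshoot} and~\ref{prop:curve}. They depend only on
Proposition~\ref{prop:markov} and are proved in Section~\ref{sec:lyapunov}.

\subsection{Finiteness of the number of jumps}

\begin{theorem}\label{thm:strong}
Let $a,b\in H^1(S;\R)$ with $b\notin V^\perp$. For almost every $s$ and every
resonant $c\in a+\R b$, there is a single class $n\in H^1(S;\Z)$ such that
$\|c-n\|_{J_i}\to0$.
\end{theorem}

\begin{proof}
Let $L$ be either $\Pi$ or the identity, and put $q=p_EL$. Call an index $i$ an
\emph{$L$-jump} if $Ln_{i+1}\ne Ln_i$. Let $Z$ be the set of typical $s$ for
which some resonant class $c(s)=a+t(s)b$ has infinitely many $L$-jumps, and
satisfies
\begin{equation}\label{eq:large}
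e^{T_{i+1}-T_i}\|q(c(s)-n_i)\|_{J_i}\ge\delta_1
\end{equation}
at all but finitely many of them. We claim that $Z$ is a null set. We work with
outer measure, so that $t(s)$ need not be chosen measurably.

We may assume that $Z$ is one of the pieces given by Lemma~\ref{lem:near}. Fix
$\eta>0$. Let $Z_m$ be the set of $s\in Z$ with $i_0(s)\le m$ such that, for all
$i\ge m$, the estimates of Proposition~\ref{prop:markov}(4) hold,
$\|q(c(s)-n_i)\|_{J_i}\le\eta$, and \eqref{eq:large} holds if $i$ is an
$L$-jump. The sets $Z_m$ increase to $Z$.

Let $J$ be a thick interval of the form $J_i(s)$ with $s\in Z_m$ and $i\ge m$.
The class $n_i$ is the same at all points of $Z_m\cap J$. Denote it by $n_J$,
let $t_J$ be the value of $t$ at one chosen point of $Z_m\cap J$, and put
\[
w_J=q(a+t_Jb-n_J)\in E .
\]
Then $\|w_J\|_J\le\eta$. For $s\in[0,1)$, let $\tau(s)$ be the first $i\ge m$
such that either $J_i$ does not meet $Z_m$, or $i>m$ and
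$Ln_{J_i}\ne Ln_{J_{i-1}}$. This is a stopping time. For $m\le i<\tau-1$ we have
$w_{J_{i+1}}-w_{J_i}=(t_{J_{i+1}}-t_{J_i})\,qb$, and both chosen points lie in
$J_i$. By Lemma~\ref{lem:near} and Proposition~\ref{prop:markov}(4),
\[
\|w_{J_{i+1}}-w_{J_i}\|_{J_{i+1}}\le e^{-2\gamma T_i}\|qb\|_{J_0}.
\]
As $T_i\ge i$, the $\rho$-th powers of these numbers have sum at most
$\eta^\rho$ if $m$ is large.

Now let $s\in Z_m$, and let $i$ be its first $L$-jump with $i\ge m$. Then
$i<\tau(s)$. The vectors $w_{J_i}$ and $q(c(s)-n_i)$ differ by
$(t_{J_i}-t(s))\,qb$. So for large $m$, \eqref{eq:large} gives
\[
e^{T_{i+1}-T_i}\|w_{J_i}\|_{J_i}\ge\delta_1-e^{-\gamma T_i}\|qb\|_{J_0}
\ge\delta_1/2 .
\]
By Proposition~\ref{prop:overshoot}, the outer measure of $Z_m$ is at most
$C(\eta/\delta_1)^\rho$. Outer measure is continuous along increasing unions.
Letting $m\to\infty$ and then $\eta\to0$ proves the claim.

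We apply the claim twice. First take $L=\Pi$. By Lemma~\ref{lem:jump}(1), for
almost every $s$ and every resonant $c$ on the line, $\Pi n_i$ is eventually
constant. By \eqref{eq:Pi}, so is $p_F(c-n_i)$. The norm of this class is
constant on the disc and tends to zero along $(J_i)$, so the class vanishes.

Next take for $L$ the identity. Lemma~\ref{lem:jump}(2) now applies to every
late jump, and the claim shows that $n_i$ is eventually constant.
\end{proof}

\subsection{Resonant classes on a line}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Assume first that $a,b\in H^1(S;\R)$. Let $s$ be typical and satisfy the
conclusion of Theorem~\ref{thm:strong}. Let $c=a+tb$ be resonant, with
$\|c-n\|_{J_i}\to0$. Each of the components of $c-n$ in $V$, $F$ and $E$ has
norm tending to zero. The first is thus a multiple of $\nu_s$, and the second
vanishes. In particular $\int_S\nu_s\wedge(c-n)=0$, that is,
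\[
t=t_n(s):=\frac1{\mu(s)}\int_S\nu_s\wedge(n-a).
\]
The third component is therefore $w_n(s)=p_E(a-n)+t_n(s)\,p_Eb$. For each $n$,
this is a smooth function of $s$ away from the zero of $\mu$.
Proposition~\ref{prop:curve} applies to each of these countably many functions.
It shows that, outside a null set, $\|w_n(s)\|_{J_i}\to0$ implies $w_n(s)=0$.
Hence $c-n\in\R\nu_s$.

In general, resonant classes have integer residues by Lemma~\ref{lem:veech}. A
class with integer residues is the sum of an integer class and an element of
$H^1(S;\R)$. If $b\in H^1(S;\R)$, then either the line has no class with integer
residues, or an integer translation brings it into $H^1(S;\R)$. If
$b\notin H^1(S;\R)$, only countably many classes of the line have integer
residues. Translate each of them to some $a'\in H^1(S;\R)$, and apply the first
case to the line $a'+\R[\Im\omega]$.
\end{proof}

\subsection{The eigenvalues of a return map}

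\begin{proof}[Proof of Theorem~\ref{thm:section}]
The directions transverse to $\Lambda$ form finitely many arcs. We work in one
of them, where $h=h_\theta$ is constant. If $h\in H^1(S;\R)$, it is dual to a
cycle carried by $\Lambda$ and positively transverse to the flow, so it pairs
non-trivially with $V_\theta$. Thus $h\notin V^\perp$ in all cases.

Let $\alpha$ be a smooth representative of $h$. The integral of $\alpha$ along a
path and the signed number of crossings with $\Lambda$ agree on loops. They
therefore differ by the increment of a measurable function on $S$. So $th$ is
resonant if and only if some measurable function of modulus one is constant
along orbits between crossings, and is multiplied by $\e(t)$ at each crossing.
In an ergodic direction, this means exactly that $\e(t)$ is an eigenvalue of
$R_\theta$. By Theorem~\ref{thm:line}, for almost every $\theta$ this happens if
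and only if
\begin{equation}\label{eq:eigen}
th-n\in V_\theta\quad\text{for some }n\in H^1(S\setminus\Sigma;\Z).
\end{equation}

In case (1), choose an integer class $n\in V$ independent of $h$. The solution
$t$ of $th-n\in V_\theta$ is a non-constant M\"obius function of the slope. It
is irrational for all but countably many $\theta$.

In case (2), none of the countably many spaces $\R h+\R n$ is equal to $V$. Each
of them contains at most one of the lines $V_\theta$. So, outside a countable
set of directions, \eqref{eq:eigen} says that $th$ is an integer class, which
means that $mt\in\Z$.
\end{proof}

\section{Construction of the thick intervals}\label{sec:markov}

We prove Proposition~\ref{prop:markov}. The use of the functions $\psi_\NN$ on
nested horocycle arcs follows \cite{Al}. Related expansion estimates appear in
\cite{CE,CF}. We derive the one we need from \eqref{eq:forni}.

\subsection{Recurrence}
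Choose a finite set $\Sigma'\supset\Sigma$ of even cardinality and a double
cover of $S$ branched exactly over $\Sigma'$. Let $\omega'$ be the lift of
$\omega$, normalized to area one. Its zeros are the points above $\Sigma'$.
Write the set $\NN$ of Section~\ref{sec:closure} as a finite union of affine
invariant submanifolds $\NN_j$, and put
\[
\psi(g)=\psi_\emptyset(g\omega')+\sum_j\psi_{\NN_j}(g\omega),\qquad
\psi(I)=\psi(g_{T_I}u_{s_I}).
\]
In genus one the sum is omitted. On a sublevel set of $\psi$, the saddle
connections of $(S,\Sigma,g\omega)$ have length bounded below. In genus at least
two, $g\omega$ then stays in a compact subset of $\MM\setminus\NN$.

For $s\in[0,1]$, the matrix $u_s$ is the product of a bounded lower triangular
matrix and of the rotation $r_\theta$ with $\theta=-\arctan s$. So, for $T\ge0$,
$g_Tu_s$ differs from $g_Tr_\theta$ by a bounded factor on the left. Changing
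$s$ by at most $e^{-2T}$ also multiplies $g_Tu_s$ on the left by a bounded
factor. Theorem~\ref{thm:emm} therefore gives $j_0$ and $C_1$ such that, for
every dyadic $I$ and every $j\ge j_0$,
\begin{equation}\label{eq:drift}
2^{-j}\sum_{I'\subset I,\ |I'|=2^{-j}|I|}\psi(I')\le\tfrac14\psi(I)+C_1 .
\end{equation}
Fix $\psi_0\ge\max(4C_1,\psi([0,1)))$. Let $p\ge\max(j_0,3)$ be a large integer,
to be chosen below. We only consider dyadic intervals whose length is a power of
$2^{-p}$, each of which has $2^p$ \emph{children}. Such an interval is declared
\emph{thick} if $\psi(I)\le\psi_0$. Property (1) holds by compactness.

Let $N_i$ be the number of generations between $J_i$ and $J_{i+1}$, so that
$T_{i+1}-T_i=N_i\,p\log2/2$. By \eqref{eq:drift}, the mean of $\psi$ over the
children of $I$ is at most $\psi_0/2$ if $I$ is thick, and at most $\psi(I)/2$
otherwise. Iterating and using Markov's inequality, we get
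\begin{equation}\label{eq:tail}
\mathbb P(N_i>k\mid J_i)\le2^{-k}.
\end{equation}
In particular the sequence $(J_i)$ is almost surely infinite, and property (2)
holds for small $\rho$.

By \eqref{eq:tail}, the Borel--Cantelli lemma and the law of large numbers for
martingale differences, almost surely $N_i=O(\log i)$ and
$N_0+\dots+N_{i-1}\le3i$ for large $i$. During the unit of time which follows
each $T_i$, the geodesic $g_Tu_s\omega$ stays in a fixed compact set. On this
set, Theorem~\ref{thm:forni} bounds $|\partial_T\log\|w\||$ by a constant
$1-\gamma_0<1$, for all non-zero $w\in V^\perp$. Hence
\[
\big|\log\|w\|_{J_i}-\log\|w\|_{J_0}\big|\le T_i-\gamma_0i+1 .
\]
Since $T_i\le3ip\log2/2$ for large $i$ and $T_{i+1}/T_i\to1$, property (4)
follows.

\subsection{Expansion}
It remains to choose $p$ so that (3) holds. Let $w\in E$ be non-zero and let
$\ell=\log\|w\|$. Given a dyadic interval $I$, use coordinates $(s,T)$ based at
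$\omega_I$, and put $M(T)=\int_0^1\ell(s,T)\,ds$. By \eqref{eq:forni},
$|\partial_T\ell|\le1$ and $|\partial_s\ell|\le e^{2T}/2$. Integrating
\eqref{eq:laplace} in $s$ gives
\[
M''(T)+2M'(T)\ge\int_0^1\Delta\ell\,ds-4e^{-2T}.
\]
We integrate this from $0$ to $T_*=p\log2/2$ and use $|M'|\le1$. The number
$M(0)$ is within $1/2$ of $\log\|w\|_I$, and $M(T_*)$ is within $1/2$ of the
mean of $\log\|w\|_{I'}$ over the children $I'$ of $I$. Therefore
\begin{equation}\label{eq:gain}
2^{-p}\sum_{I'}\log\frac{\|w\|_{I'}}{\|w\|_I}
\ge\frac12\int_0^{T_*}\!\!\int_0^1\Delta\ell\,ds\,dT-3\ge-3 .
\end{equation}

Consider the integral of $\Delta\ell\,ds\,dT$ over the cell
$[0,1]\times[0,\log2/2]$, based at an arbitrary surface. It depends continuously
on the surface and on the line $\R w$. If it vanished, $\ell$ would be constant
on the cell by \eqref{eq:forni}, hence on the whole disc by analyticity, and $w$
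would belong to $F$. The bundle $E$ is continuous over $\MM\setminus\NN$. So by
compactness the integral is at least some $\kappa>0$, for all non-zero $w\in E$
and all base surfaces $g\omega$ with $\psi(g)\le\psi_0$. This constant does not
depend on $p$.

Suppose now that $I$ is thick. The region of integration in \eqref{eq:gain} is
tiled by the cells based at the surfaces $\omega_{I''}$, where $I''\subset I$ is
dyadic with $|I''|=2^{-j}|I|$ and $0\le j<p$. Such a cell is counted with weight
$2^{-j}$. For each $j\ge j_0$, at least half of these intervals satisfy
$\psi(I'')\le\psi_0$, by \eqref{eq:drift}. The double integral is therefore at
least $\kappa(p-j_0)/2$. We choose $p$ so that the left side of \eqref{eq:gain}
is at least $5$ for all thick $I$.

The increment of $\log\|w\|$ from $J_i$ to $J_{i+1}$ is a sum of $N_i$ bounded
increments. The first has conditional mean at least $5$, and the others at least
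$-3$. By \eqref{eq:tail}, $\EE(N_i-1\mid J_i)\le1$. Optional stopping gives
property (3). \qed

\section{Small vectors under the cocycle}\label{sec:lyapunov}

For non-zero $w\in E$ put $Y_i(w)=\log\|w\|_{J_{i+1}}-\log\|w\|_{J_i}$. Then
$|Y_i(w)|\le T_{i+1}-T_i+1$. By Proposition~\ref{prop:markov}, the conditional
law of $Y_i(w)$ given $J_i$ has mean at least $2$ and a uniform exponential
tail. This remains true if $w$ is a function of $J_i$.

\subsection{Growth hidden in an excursion}
A vector which stays small at all thick times is unlikely to meet an excursion
long enough to make it large.

\begin{proposition}\label{prop:overshoot}
There is a constant $C$ with the following property. Let $\eta>0$, and let
$\tau\ge m$ be a stopping time for $(J_i)$, possibly infinite. For
$m\le i<\tau$, let $w_i\in E$ be determined by $J_i$. Assume that
\[
\|w_i\|_{J_i}\le\eta,\qquad
\sum_{m\le i<\tau-1}\|w_{i+1}-w_i\|_{J_{i+1}}^\rho\le\eta^\rho .
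\]
Then, for every $\delta>0$, the probability that
$e^{T_{i+1}-T_i}\|w_i\|_{J_i}\ge\delta$ for some $m\le i<\tau$ is at most
$C(\eta/\delta)^\rho$.
\end{proposition}

\begin{proof}
Because of the uniform tails, there is $K>0$ such that
$\EE(\min(Y_i(w),K)\mid J_i)\ge1$ for all $i$ and all non-zero $w\in E$. Put
$H_i(w)=\min(\|w\|_{J_i},e^K\eta)^\rho$. On the event $i<\tau$ we have
$H_i(w_i)=\|w_i\|_{J_i}^\rho$, and Jensen's inequality gives
\[
\EE(H_{i+1}(w_i)\mid J_i)\ge e^\rho H_i(w_i).
\]
On the other hand $|H_i(w)-H_i(w')|\le\|w-w'\|_{J_i}^\rho$. By telescoping, for
every $k$,
\[
\sum_{m\le i<\min(\tau,k)}\big(H_{i+1}(w_i)-H_i(w_i)\big)
\le(e^{\rho K}+1)\,\eta^\rho .
\]
Take expectations and let $k\to\infty$. We obtain
\[
(e^\rho-1)\,\EE\sum_{m\le i<\tau}\|w_i\|_{J_i}^\rho\le(e^{\rho K}+1)\,\eta^\rho .
\]
By Proposition~\ref{prop:markov}(2), the conditional probability that
$e^{T_{i+1}-T_i}\|w_i\|_{J_i}\ge\delta$ is at most
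$2\delta^{-\rho}\|w_i\|_{J_i}^\rho$. It remains to sum over $i$.
\end{proof}

\subsection{Vectors depending on the direction}
In \cite{AD}, the final step is that a fixed vector is almost never contracted.
We need this for a vector which moves with $s$. The gap in
Proposition~\ref{prop:markov}(4) makes the motion negligible.

\begin{proposition}\label{prop:curve}
Let $U\subset(0,1)$ be open and let $w:U\to E$ be locally Lipschitz. For almost
every $s\in U$ with $w(s)\ne0$, we have $\|w(s)\|_{J_i}\to\infty$.
\end{proposition}

\begin{proof}
We may assume that $E\ne0$. Put $w_i=w(s_{J_i})$ when this is defined and
non-zero, and otherwise let $w_i$ be a fixed non-zero vector. By the law of
large numbers for martingale differences, $\sum_{i<k}Y_i(w_i)\to+\infty$ almost
surely.

Let $s\in U$ be typical with $w(s)\ne0$. Then
$\|w_i-w(s)\|_{J_0}=O(e^{-2T_i})$. Proposition~\ref{prop:markov}(4) gives, for
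$J\in\{J_i,J_{i+1}\}$,
\[
\frac{\|w_i-w(s)\|_J}{\|w(s)\|_J}
=O\big(e^{-2T_i}e^{2(1-2\gamma)T_i}\big)=O(e^{-4\gamma i}).
\]
So the differences $Y_i(w(s))-Y_i(w_i)$ are summable. Hence
$\log\|w(s)\|_{J_k}=\log\|w(s)\|_{J_0}+\sum_{i<k}Y_i(w(s))$ tends to $+\infty$.
\end{proof}

\section{The collision class of a rational polygon}

We return to a rational polygon $P$. For a side $e$, let $\sigma_e\in G$ be the
linear part of the reflection in $e$. The unfolding $S$ is obtained from
$P\times G$ by gluing $(x,g)$ to $(x,g\sigma_e)$ for $x\in e$, with the chart
$x\mapsto gx$ on the copy $P\times\{g\}$. Let $\Sigma$ be the set of vertices
and $\Lambda$ the union of the edges. If $\theta$ lies on no mirror of $G$, the
return map $R_\theta$ is isomorphic to $\BB_\theta$. In view of
Theorem~\ref{thm:section}, we must decide when $h_\theta$ is tautological, and
find its divisibility.

The group $G$ acts on $S$ by isometries, through left multiplication. For a
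reflection $\sigma\in G$, let $\Lambda_\sigma$ be the union of the edges
parallel to its mirror. The side $e$ of the copy $g$ lies in $\Lambda_\sigma$
exactly when $g\sigma_eg^{-1}=\sigma$. Thus $\sigma$ fixes $\Lambda_\sigma$
pointwise and exchanges its two sides. Let
$\chi_\sigma\in H^1(S\setminus\Sigma;\Z)$ count the crossings with
$\Lambda_\sigma$, with signs given by a fixed normal to the mirror.

\begin{lemma}\label{lem:walls}
If a $G$-invariant subgroup of $H^1(S\setminus\Sigma;\R)$ contains one of the
classes $h_\theta$, it contains $2\chi_\sigma$ for every reflection $\sigma$.
\end{lemma}

\begin{proof}
The class $h_\theta$ depends only on the arc between mirrors which contains
$\theta$. The group $G$ permutes these arcs transitively and
$g^*h_{g\theta}=h_\theta$, so the subgroup contains all the $h_\theta$. When
$\theta$ crosses the mirror of $\sigma$, the class $h_\theta$ changes by
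$\pm2\chi_\sigma$.
\end{proof}

\subsection{Tautological collision classes}

\begin{proposition}\label{prop:taut}
The class $h_\theta$ belongs to $V$ if and only if $P$ is integrable. In that
case $V$ is defined over $\Q$.
\end{proposition}

\begin{proof}
Above a vertex of angle $\pi k/l$, in lowest terms, there meet $2l$ edges.
Exactly two of them are parallel to any given one, and these two bound sectors
of angle $\pi k$.

If $P$ is integrable then $k=1$ at all vertices. So $S$ is a torus and each
$\Lambda_\sigma$ is a union of closed geodesics. Hence
$h_\theta\in H^1(S;\R)=V$.

Conversely, suppose that $h_\theta\in V$. Fix a vertex and a side $e$ ending
there, and put $\sigma=\sigma_e$. Choose coordinates in which $e$ is horizontal.
By Lemma~\ref{lem:walls}, $\chi_\sigma\in V$. As
$\sigma^*\chi_\sigma=-\chi_\sigma$, we have $\chi_\sigma=\lambda[dy]$ for some
real $\lambda$. Here $\lambda\ne0$, because the cycle $\Lambda_\sigma$, oriented
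to the right, has non-zero holonomy.

There is therefore a function $U$ on $S\setminus(\Lambda_\sigma\cup\Sigma)$ with
$dU=\lambda\,dy$, which drops by one at each positive crossing of
$\Lambda_\sigma$. The function $U+U\circ\sigma$ is locally constant and has the
same limit on both sides of $\Lambda_\sigma$. It is thus constant, and we
normalize $U$ so that it vanishes. The limits of $U$ on the two sides of
$\Lambda_\sigma$ are then $\pm1/2$.

Now $U$ extends continuously to the compact surface obtained by cutting $S$
along $\Lambda_\sigma$. It has no local extremum at an interior point, conical
or not. Hence $|U|\le1/2$. In a sector at our vertex bounded by
$\Lambda_\sigma$, we have $U=\pm\frac12+\lambda y$, with $y$ measured from the
vertex. If the angle of the sector exceeded $\pi$, then $y$ would take both
signs in it, and $|U|$ would exceed $1/2$. So $k=1$.

All the angles of $P$ are therefore of the form $\pi/l_j$. In particular $P$ is
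convex and $\sum_j(1-1/l_j)=2$. The solutions with all $l_j\ge2$ are
$(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$.
\end{proof}

\subsection{Divisibility}

\begin{proposition}\label{prop:two}
The largest integer dividing $h_\theta$ is $2$.
\end{proposition}

\begin{proof}
A loop in $S\setminus\Sigma$ crosses $\Lambda$ an even number of times, since
$\det g$ changes sign at each crossing. So $2$ divides $h_\theta$.

Suppose that the sides of $P$ have only two directions. The outward normals,
weighted by length, add up to zero, so two sides $e$ and $e'$ have opposite
outward normals. Consider the loop which leaves the copy $1$ through $e$ and
comes back from the copy $\sigma_e$ through $e'$. Its two crossings have the
same sign, so $h_\theta$ takes the value $\pm2$ on it.

Otherwise there are three distinct side reflections
$\sigma_1,\sigma_2,\sigma_3$. By Lemma~\ref{lem:walls}, applied to the subgroups
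$mH^1(S\setminus\Sigma;\Z)$, it suffices to find a loop which crosses some
$\Lambda_\sigma$ exactly once. A relation $\sigma_{e_1}\cdots\sigma_{e_k}=1$
gives a loop through the copies $g_j=\sigma_{e_1}\cdots\sigma_{e_j}$. Its $j$-th
crossing is with $\Lambda_\sigma$ for
$\sigma=g_{j-1}\sigma_{e_j}g_{j-1}^{-1}$.

Assume first that $\sigma_1=\sigma_2\sigma_3\sigma_2$ for some numbering. The
relation $\sigma_1\sigma_2\sigma_3\sigma_2=1$ gives the reflections
\[
\sigma_1,\quad\sigma_1\sigma_2\sigma_1,\quad\sigma_1,\quad\sigma_2 .
\]
If $\sigma_1$ and $\sigma_2$ commuted we would have $\sigma_3=\sigma_1$. So
$\sigma_2$ occurs exactly once.

Assume now that there is no such numbering. Three lines in the plane cannot be
pairwise perpendicular, so we may suppose that the rotation $\sigma_3\sigma_2$
is not $\pm1$. It then commutes with no reflection. As
$\sigma_1\sigma_2\sigma_3$ is a reflection, we have the relation
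$(\sigma_1\sigma_2\sigma_3)^2=1$. It gives
\[
\sigma_1,\quad\sigma_1\sigma_2\sigma_1,\quad
\sigma_1(\sigma_2\sigma_3\sigma_2)\sigma_1,\quad
(\sigma_3\sigma_2)\sigma_1(\sigma_3\sigma_2)^{-1},\quad
\sigma_3\sigma_2\sigma_3,\quad\sigma_3 ,
\]
and under our assumptions $\sigma_1$ occurs exactly once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:billiard}]
By Proposition~\ref{prop:taut}, an integrable polygon falls under case (1) of
Theorem~\ref{thm:section}, and every other rational polygon under case (2). In
the latter case $m=2$ by Proposition~\ref{prop:two}.
\end{proof}

\begin{thebibliography}{EMM15}

\bibitem[Al+21]{Al} H. Al-Saqban, P. Apisa, A. Erchenko, O. Khalil, S. Mirzadeh,
C. Uyanik, \textit{Exceptional directions for the Teichm\"uller geodesic flow
and Hausdorff dimension}, J. Eur. Math. Soc. \textbf{23} (2021) 1423--1476.

\bibitem[ACF24]{ACF} F. Arana-Herrera, J. Chaika, G. Forni,
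\textit{Weak mixing in rational billiards}, arXiv:2410.11117 (2024).

\bibitem[AD16]{AD} A. Avila, V. Delecroix,
\textit{Weak mixing directions in non-arithmetic Veech surfaces},
J. Amer. Math. Soc. \textbf{29} (2016) 1167--1208.

\bibitem[AEM17]{AEM} A. Avila, A. Eskin, M. M\"oller,
\textit{Symplectic and isometric $\SL(2,\R)$-invariant subbundles of the Hodge
bundle}, J. Reine Angew. Math. \textbf{732} (2017) 1--20.

\bibitem[AF07]{AF} A. Avila, G. Forni,
\textit{Weak mixing for interval exchange transformations and translation
flows}, Ann. of Math. \textbf{165} (2007) 637--664.

\bibitem[BN04]{BN} M. Boshernitzan, A. Nogueira,
\textit{Generalized eigenfunctions of interval exchange maps},
Ergodic Theory Dynam. Systems \textbf{24} (2004) 697--705.

\bibitem[CE15]{CE} J. Chaika, A. Eskin,
\textit{Every flat surface is Birkhoff and Oseledets generic in almost every
direction}, J. Mod. Dyn. \textbf{9} (2015) 1--23.

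\bibitem[CF26]{CF} J. Chaika, G. Forni,
\textit{Weakly mixing polygonal billiards},
Ann. of Math. \textbf{203} (2026) 695--735.

\bibitem[EMM15]{EMM} A. Eskin, M. Mirzakhani, A. Mohammadi,
\textit{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$
action on moduli space}, Ann. of Math. \textbf{182} (2015) 673--721.

\bibitem[Fi17]{Fi} S. Filip,
\textit{Zero Lyapunov exponents and monodromy of the Kontsevich--Zorich
cocycle}, Duke Math. J. \textbf{166} (2017) 657--706.

\bibitem[Fo02]{Fo} G. Forni,
\textit{Deviation of ergodic averages for area-preserving flows on surfaces of
higher genus}, Ann. of Math. \textbf{155} (2002) 1--103.

\bibitem[FMZ14]{FMZ} G. Forni, C. Matheus, A. Zorich,
\textit{Lyapunov spectrum of invariant subbundles of the Hodge bundle},
Ergodic Theory Dynam. Systems \textbf{34} (2014) 353--408.

\bibitem[GK88]{GK} E. Gutkin, A. Katok, \textit{Weakly mixing billiards},
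Holomorphic dynamics, Lecture Notes in Math. \textbf{1345}, Springer (1988)
163--176.

\bibitem[Ka80]{Ka} A. Katok,
\textit{Interval exchange transformations and some special flows are not
mixing}, Israel J. Math. \textbf{35} (1980) 301--310.

\bibitem[KMS86]{KMS} S. Kerckhoff, H. Masur, J. Smillie,
\textit{Ergodicity of billiard flows and quadratic differentials},
Ann. of Math. \textbf{124} (1986) 293--311.

\bibitem[MW14]{MW} Y. Minsky, B. Weiss,
\textit{Cohomology classes represented by measured foliations, and Mahler's
question for interval exchanges},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014) 245--284.

\bibitem[Ve84]{Ve} W. A. Veech,
\textit{The metric theory of interval exchange transformations. I. Generic
spectral properties}, Amer. J. Math. \textbf{106} (1984) 1331--1359.

\bibitem[Wr14]{Wr} A. Wright,
\textit{The field of definition of affine invariant submanifolds of the moduli
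space of abelian differentials}, Geom. Topol. \textbf{18} (2014) 1323--1341.

\end{thebibliography}
\end{document}
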